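\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm d}
\newcommand{\les}{\lesssim}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
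\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Non-unique trajectories for almost Lipschitz Euler flows]{Almost everywhere non-uniqueness of Lagrangian trajectories for almost Lipschitz Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the unforced incompressible Euler equations on $\T^d$, $d\geq2$, which belong to $C^\beta_{t,x}$ for every $\beta<1$ and for which almost every point is the origin of a continuum of Lagrangian trajectories. The H\"older range is optimal. Earlier examples of non-uniqueness on a set of positive measure came from convex integration and stopped at the Onsager exponent $1/3$. Our solutions conserve energy and are uniform limits of solutions with bounded vorticity. In two dimensions they approximate every smooth solution. The proof uses a hierarchy of vortex dipoles which pass material arcs from one scale to the next. Each dipole is then captured by a third vortex, and a topological shooting argument arranges all the captures at once.
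\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq 2$, $T>0$ and $\T^d=\R^d/\mathbb Z^d$. The subject of this paper is the equation for particle paths
\begin{equation}\label{eq:ode}
\frac{\dif}{\dif t}X_t=v(t,X_t),\quad t\in[0,T],\qquad X_0=x,
\end{equation}
when $v$ is a weak solution of the Euler equations without external force,
\begin{equation}\label{eq:euler}
\partial_tv+\dv(v\otimes v)+\nabla\pi=0,\qquad \dv v=0\qquad\text{on }[0,T]\times\T^d .
\end{equation}

\begin{definition}
Let $v$ be continuous. A Lagrangian trajectory from $x$ is a $C^1$ solution of \eqref{eq:ode}. We write $\cF_t(x)$ for the set of the positions at time $t$ of all Lagrangian trajectories from $x$.
\end{definition}

In the Lagrangian picture of turbulence, the initial position of a particle does not determine its future \cite{BGK98}. If the velocity may be prescribed freely, this can happen at any H\"older exponent below one. It is much less clear what the Euler equations permit.

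L\"u, R\"ockner and Zhu \cite[Corollary 1.3]{LRZ25} proved that for each $\beta<\frac13$ there is a dissipative solution $v\in C^\beta([0,T]\times\T^3)$ whose trajectories are non-unique on a set of positive measure. As they point out, non-uniqueness in this range can also be deduced from \cite{BSW23,Row24}. At the other end of the scale, a Lipschitz or log-Lipschitz field has unique trajectories. To our knowledge the whole range $\frac13\leq\beta<1$ was open. In particular, it was not known whether the rigidity that sets in above Onsager's exponent restores uniqueness from almost every point.

Our main result shows that it does not.

\begin{theorem}\label{thm:main}
Let $\bar v$ be a smooth solution of \eqref{eq:euler} on $[0,T]\times\T^2$, and let $\beta_0\in(0,1)$ and $\eta>0$. There is a weak solution $v$ of \eqref{eq:euler} with $\|v-\bar v\|_{C^{\beta_0}([0,T]\times\T^2)}\leq\eta$ and the following properties.

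\noindent(1). $v\in C^\beta([0,T]\times\T^2)$ for every $\beta<1$. More precisely, for $0<|x-y|\leq\frac12$,
\begin{equation}\label{eq:modulus}
|v(t,x)-v(t,y)|\leq C|x-y|\exp\Big(C\big|\log|x-y|\big|^{2/3}\Big).
\end{equation}

\noindent(2). $v$ is a uniform limit of solutions of \eqref{eq:euler} with bounded vorticity, and it conserves the kinetic energy. Moreover $v\in C([0,T];W^{1,s})$ with $s=\frac{101}{100}$, and $\curl v$ is transported by the regular Lagrangian flow of $v$.

\noindent(3). For almost every $x\in\T^2$ and every $t\in(0,T]$, the set $\cF_t(x)$ contains a compact connected set with more than one point.
\end{theorem}

This determines the H\"older threshold for uniqueness of Euler trajectories in every dimension.

\begin{corollary}\label{cor:sharp}
Let $d\geq2$ and $\beta\in(0,1]$. All weak solutions of \eqref{eq:euler} in $C^{0,\beta}([0,T]\times\T^d)$ have a unique trajectory from almost every point if and only if $\beta=1$. For $\beta<1$ there is an energy conserving solution in this class with a continuum of trajectories from almost every point.
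\end{corollary}

There is also an Eulerian formulation.

\begin{corollary}\label{cor:ce}
For $v$ as in Theorem \ref{thm:main}, the equation $\partial_t\rho+\dv(v\rho)=0$ has two distinct weakly continuous solutions, with values in the probability measures on $\T^2$, which start from the Lebesgue measure.
\end{corollary}

\begin{remark}
The theorem concerns trajectories, and not bounded densities. Since $v$ is a Sobolev field, bounded solutions of the transport equation are unique \cite{DL89}. So we do not extend beyond $\beta=\frac13$ the non-uniqueness of H\"older densities in \cite[Theorem 1.2]{LRZ25}, or the anomalous dissipation in \cite{BSW23}. The exponent $s$ has not been optimized. It cannot exceed $2$ by \cite{CC21}, and our method does not reach all $s<2$.
\end{remark}

\subsection{Convex integration and the Onsager exponent}
Solutions in $C^\beta$ conserve energy for $\beta>\frac13$ \cite{CET94}. They need not do so for $\beta<\frac13$, by \cite{Ise18,BDLSV19} in three dimensions and \cite{GR24} in two. The examples of \cite{BSW23,LRZ25} couple convex integration schemes of this kind to a passive scalar, and the restriction $\beta<\frac13$ is inherited from the scheme. The paper \cite{LRZ25} also gives solutions in $L^1_tW^{1,s}$, $s<d$, with non-unique trajectories, but with no continuity in space.

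We do not use convex integration. Each of our approximations is an exact solution in the uniqueness class of Yudovich \cite{Yud63}.

\subsection{Previous results for general vector fields}
A divergence-free field in $L^1_tW^{1,s}$ has a unique regular Lagrangian flow \cite{DL89}. If $s>d$, it has a unique trajectory from almost every point \cite{CC21}. For $s<d$ the latter statement was disproved by Bru\`e, Colombo and De Lellis \cite{BCDL21}. Examples with non-uniqueness on a set of full measure are due to Pitcho and Sorella \cite{PS23} and to Kumar \cite{Kum24}. For H\"older fields see also \cite{DEIJ22,GGS26}.

The constructions closest in spirit to ours are \cite{Kum24} and the earlier work of Fefferman, Pooley and Rodrigo \cite{FPR21}. There, small blobs are moved around on a hierarchy of scales by a field that is chosen at will. In our setting only the initial datum can be chosen, and every piece of vorticity persists after it has served its purpose.

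\subsection{Previous results on concentrated vortices}
Vortices of small radius $\eps$ move like point vortices on fixed time intervals \cite{MP93}. Meyer \cite{Mey25} showed that nearly circular vortices remain concentrated for times that are a power of $1/\eps$, as long as they stay apart. His proof uses a stability estimate for the logarithmic energy which builds on Yan and Yao \cite{YY22}. Appendix \ref{app:tools} adapts his argument to one patch in an external field, because we need bounds independent of the number of vortices.

The scattering of a dipole by a third vortex is classical \cite{Are79}. Dipoles were used as building blocks, within convex integration, in \cite{BCK24}. Controlling unstable directions by a topological argument is Wa\.zewski's method; see \cite{CMM11} for its use with multi-solitons. That the motion of a few stirrers forces material lines to stretch is the principle of topological stirring \cite{BAS00}.

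\subsection{Ideas of the proof}

\subsubsection{Passing an arc between scales}
Two opposite vortices at distance $a$ travel in a straight line, and they hardly disturb the fluid outside a thin corridor around their track. A material arc that crosses the corridor ahead of them cannot be crossed by the vortices. It is therefore dragged along the track.

We use tracks of length about $L_n=2^{-n^3}$, alternately horizontal and vertical, such that each track of level $n+1$ crosses one of level $n$. The dipoles of level $n$ cover their tracks in a time $\tau_n\gg\tau_{n+1}$. An arc of length at most $L_N$ is then handed from level $N$ to level $N-1$, and so on, until it has macroscopic size. In the limit $N\to\infty$ the arc starts as a point.

The corridors are so thin that the tracks accumulate on a Cantor set of positive measure. All ratios of scales at level $n$ are powers of $2^{n^2}=L_n^{-o(1)}$, and this is why the velocity is almost Lipschitz.

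\subsubsection{Stopping the dipoles}
The main difficulty is that a dipole does not stop at time $\tau_n$. Left alone, it would run into other vortices, and we would lose all control of the H\"older norm.

We place a third vortex at the end of each track. The three-vortex problem has an unstable rotating collinear equilibrium, and its stable manifold contains orbits along which a dipole arrives from infinity. The dipole is captured if it is aimed exactly right. The right aim depends on the motion of all the other vortices, and we cannot compute it. Instead we give each dipole one parameter, a slight imbalance of its circulations, and we find an explicit region of the shape space which orbits can only leave transversally. The Poincar\'e--Miranda theorem then provides parameters for which every dipole is captured and stays captured until time $T$.

\subsubsection{From positive measure to full measure}
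The construction works on any open set where the background vorticity is locally constant. So we repeat it, at much smaller scales, in the complement of the first Cantor set and of the boundaries of the first vortices. This includes the interior of those vortices. Countably many such generations exhaust the torus up to a null set.

\subsection{Organization of the paper}
Section \ref{sec:con} defines the initial data, states the main proposition and deduces the results above. The proposition is proved in Section \ref{sec:proof}. Appendix \ref{app:tools} treats a single patch, and Appendix \ref{app:three} treats the three-vortex system.

\medskip
\noindent{\bf Notations.} Except in the proof of Corollary \ref{cor:sharp}, the dimension is two.
\begin{itemize}
\item We identify small subsets of $\T^2$ with subsets of $\R^2=\mathbb C$, so that $x^\perp=ix$. Balls $B(x,\varrho)$ and rectangles are closed.
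\item $K$ is the Biot--Savart kernel of $\T^2$. Near the origin $K(x)=\frac{x^\perp}{2\pi|x|^2}+K_0(x)$ with $K_0$ smooth, and $\curl (K*\omega)=\omega-\int\omega$.
\item For bounded $\omega_0$, Yudovich's theorem gives a unique solution $v=K*\omega$ of \eqref{eq:euler} with $\omega(t)=\omega_0\circ X_t^{-1}$. Here $X_t$ is the flow of $v$, which consists of area preserving homeomorphisms. The flow depends continuously on $\omega_0\in L^\infty$ in the uniform norm. See \cite{Yud63} and \cite[Chapter 8]{MB02}.
\item $A\les B$ and $A=O(B)$ mean $|A|\leq CB$, and $A\asymp B$ means $A\les B\les A$.
\end{itemize}

\section{Construction of non-unique trajectories in $C^{1-}_{t,x}$ scales}\label{sec:con}

For large integers $n$ we set $\lambda_n=2^{n^2}$ and define the lengths
\begin{equation}\label{par:1}
L_n=2^{-n^3},\quad m_n=2^{-n}L_n,\quad w_n=\tfrac1{10}m_{n+1},\quad d_n=\lambda_n^{-5}L_n,\quad a_n=\lambda_n^{-20}L_n .
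\end{equation}
The aiming tolerance, flight time, speed, circulation and relative core radius are
\begin{equation}\label{par:2}
\kappa_n=\lambda_n^{-6},\quad \tau_n=\lambda_n^{-7},\quad V_n=\frac{L_n}{\tau_n},\quad \Gamma_n=a_nV_n=\lambda_n^{-3}d_n^2,\quad \eps_n=\lambda_n^{-240}.
\end{equation}
For large $n$,
\begin{equation}\label{par:3}
m_{n+1}\geq\lambda_nd_n,\quad V_n\tau_{n+1}\leq m_n,\quad V_{n+1}\leq V_n=\lambda_n^{12}d_n,\quad \Gamma_na_n^{-2}=\lambda_n^{27}.
\end{equation}

\subsection{Trees of rectangles}
A \emph{rectangle of level $n$} is an axis-parallel rectangle $R$ with isometric coordinates $(y_1,y_2)\in[0,L_n]\times[0,L_{n+1}]$. Its \emph{track} $\sigma_R$ is the segment from
\[
A_R=(m_n,\,L_{n+1}-2m_{n+1})\qquad\text{to}\qquad Q_R=(L_n-m_n,\,L_{n+1}-2m_{n+1}).
\]
Let $e_R$ be the unit vector from $A_R$ towards $Q_R$.

Cut $[4m_n,L_n-4m_n]\times[0,L_{n+1}]$ into slices of width $L_{n+2}$ in the $y_1$ direction. These slices are the \emph{children} of $R$, and $R$ is their \emph{parent}. They are rectangles of level $n+1$ whose first coordinate is $y_2$. The track of each child crosses $\sigma_R$.

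A \em{schedule} for $R$ is given by
\[
P_R(t)=A_R+\min\{V_nt,|Q_R-A_R|\}\,e_R,\qquad M_R(t)=\{P_R(t),Q_R\}.
\]
\em The \emph{zone} $\cN_R(t)\subset R$ is the closed $w_n$-neighbourhood of $M_R(t)$.

A \emph{generation} consists of finitely many rectangles of the same level with disjoint interiors, called roots, together with all their descendants.

\begin{lemma}\label{lem:geo}
Let $R\neq R'$ belong to the same generation and have levels $n,n'$.

\noindent(1). $\sigma_R$ is at distance at least $2m_{n+1}$ from $\partial R$, and from every rectangle of the generation whose level is at least $n+2$.

\noindent(2). If $t\leq t'$ and $R'$ is not the parent of $R$, then $\dist(M_R(t),M_{R'}(t'))\geq m_{\min(n,n')+1}$, and hence $\cN_R(t)\cap\cN_{R'}(t')=\emptyset$. For $t=t'$ this holds for all $R\neq R'$.

\noindent(3). We have $\dist(\sigma_R,\cN_{R'}(t))>3w_n$, except possibly when $R'$ is a child of $R$ and $t<\tau_{n+1}$, or $R'$ is the parent of $R$ and $t>\tau_n$.
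\end{lemma}

\begin{proof}
The grandchildren of $R$ lie in $\{y_2\leq L_{n+1}-4m_{n+1}\}$, which gives (1). Hence $\dist(\sigma_R,\sigma_{R'})\geq 2m_{\min(n,n')+1}$, unless one rectangle is a child of the other.

Suppose that $R'$ is a child of $R$. For $t\geq\tau_{n+1}$ we have $M_{R'}(t)=\{Q_{R'}\}$, and this point is at distance $m_{n+1}$ from $\sigma_R$. For $t\leq\tau_{n+1}$ the point $P_R(t)$ lies in $\{y_1\leq2m_n\}$ by \eqref{par:3}, so $\dist(M_R(t),R')\geq2m_n$. These facts imply (2) and (3).
\end{proof}

\subsection{The initial data}
To a rectangle $R$ of level $n$ we attach three discs
\[
S_{R,1}=B(A_R+ia_ne_R,\eps_na_n),\qquad S_{R,2}=B(Q_R,\eps_na_n),\qquad S_{R,3}=B(A_R,\eps_na_n),
\]
and a parameter $\alpha_R\in[-\kappa_n,\kappa_n]$. Let $\rho_{R,j}$ be the uniform probability density on $S_{R,j}$, and set
\begin{equation}\label{def:omR}
\omega_R=2\pi\Gamma_n\sum_{j=1}^3g_j\rho_{R,j},\qquad (g_1,g_2,g_3)=(1+\mu_R,\,1,\,-1),\qquad \mu_R=\frac{\alpha_Ra_n}{L_n}.
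\end{equation}
The first and third discs form a dipole which moves towards $Q_R$ at speed about $V_n$. The discs do not depend on $\alpha_R$, and $\|\omega_R\|_{L^\infty}\les\lambda_n^{507}$.

Let $\bar\omega$ be a function which is constant on each square of a grid in $\T^2$. Let $Z_0$ be the union of the grid lines, and fix a large integer $n_0$. We define generations $\cT_k$ and closed nowhere dense sets $Z_k$, $k\geq1$, by induction.

Given $Z_{k-1}$, choose $b_k>0$ such that $\{\dist(\cdot,Z_{k-1})\geq2b_k\}$ has measure at least $\frac34|\T^2\setminus Z_{k-1}|$. Put
\[
\Omega_k=\{\dist(\cdot,Z_{k-1})\geq b_k\}.
\]
Next choose a large integer $n_k>n_{k-1}$ with $2L_{n_k}<b_k$. The roots of $\cT_k$ are the dyadic $L_{n_k}\times L_{n_k+1}$ rectangles contained in $\Omega_k$. Let $E_{k,n}$ be the union of the rectangles of level $n$ in $\cT_k$, and define
\[
E_k=\bigcap_{n\geq n_k}E_{k,n},\qquad Z_k=Z_{k-1}\cup E_k\cup\bigcup_{R\in\cT_k}\bigcup_{j=1}^3\partial S_{R,j}.
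\]
The circles can accumulate only on $E_k$, so $Z_k$ is closed. Every $R\in\cT_k$ meets $E_k$.

Since $|E_{k,n+1}|=(1-2^{3-n})|E_{k,n}|$, the set $E_k$ fills at least half of $\T^2\setminus Z_{k-1}$. The grid lines and circles are null sets, so
\begin{equation}\label{eq:full}
\Big|\bigcup_{k\geq1}E_k\Big|=1 .
\end{equation}

Let $\cT^N$ be the finite set of rectangles, of all generations, whose level is at most $N$. For $\alpha=(\alpha_R)_{R\in\cT^N}$ we consider the Yudovich solution with initial datum
\begin{equation}\label{def:data}
\omega_0^{N,\alpha}=\bar\omega+\sum_{R\in\cT^N}\omega_R .
\end{equation}

\begin{proposition}\label{prop:main}
Given $T$, $\bar\omega$ and $n_0$, the integers $n_k$ can be chosen so that the following holds. For every $N$ there is a parameter $\alpha^N$ for which the solution $v^N$ with datum \eqref{def:data}, and its flow $X^N$, have these properties on $[0,T]$.

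\noindent(1). $|v^N|\leq C$, and $v^N$ satisfies \eqref{eq:modulus}, with $C$ depending only on $\|\bar\omega\|_{L^\infty}$.

\noindent(2). For each $k\geq1$ and $t\in(0,T]$ there is $c(k,t)>0$ such that, for all large $N$, every rectangle of level $N$ in $\cT_k$ contains a segment $J$ with $\diam X_t^N(J)\geq c(k,t)$.
\end{proposition}

We prove this in Section \ref{sec:proof}. First we derive the main results from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a Galilean transformation we may assume that $\bar v$ has mean zero. Let $\bar\omega$ be obtained by averaging $\curl\bar v(0)$ over the squares of a fine grid.

The fields $v^N$ are bounded in $L^\infty_tC^\beta_x$ for each $\beta<1$. The Leray projection $\mathbb P$ is bounded on $C^\beta$, and $\partial_tv^N=-\mathbb P\dv(v^N\otimes v^N)$. Mollifying in space at scale $|t-t'|$ shows that $v^N$ is bounded in $C^\beta_{t,x}$, by a constant depending only on $\beta$ and $\bar v$.

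Pass to a subsequence along which $v^N\to v$ uniformly and $\alpha^N_R$ converges for every $R$. Then $v$ solves \eqref{eq:euler}, satisfies (1), and conserves energy because each $v^N$ does.

A generation has at most $\lambda_n^4L_n^{-2}$ rectangles of level $n$. The sum of their vorticities is therefore $O(\lambda_n^{-9})$ in $L^1$ and $O(\lambda_n^{507})$ in $L^\infty$, hence $O(\lambda_n^{-3})$ in $L^s$. At most $n$ generations contain level $n$. So the data \eqref{def:data} converge in $L^s$, to a limit within $O(\lambda_{n_0}^{-1})$ of $\bar\omega$.

The $L^s$ norm of the vorticity is conserved, so $v\in L^\infty_tW^{1,s}$. By the stability theorem of \cite{DL89}, $X^N$ converges in measure to the regular Lagrangian flow of $v$. Thus $\curl v$ is transported by this flow, and it is continuous in time with values in $L^s$. This proves (2).

If the grid is fine and $n_0$ is large, then $\|v(0)-\bar v(0)\|_{L^2}$ is as small as we wish. By the relative energy inequality, so is $\|v-\bar v\|_{L^\infty_tL^2}$. Interpolating with the bound in $C^\beta_{t,x}$ for some $\beta>\beta_0$ gives $\|v-\bar v\|_{C^{\beta_0}_{t,x}}\leq\eta$.

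Finally let $x\in E_k$ and $t\in(0,T]$. Let $J_N$ be the segment provided by Proposition \ref{prop:main} in a rectangle of level $N$ containing $x$. A subsequence of the arcs $X_t^N(J_N)$ converges in the Hausdorff metric to a compact connected set of diameter at least $c(k,t)$.

Each point of this set is a limit of points $X_t^N(x_N)$ with $x_N\to x$. By the Arzel\`a--Ascoli theorem, a subsequence of the curves $X^N_\cdot(x_N)$ converges to a trajectory of $v$ from $x$. So the set lies in $\cF_t(x)$. Together with \eqref{eq:full} this proves (3).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:sharp} and \ref{cor:ce}]
The case $\beta=1$ is the Cauchy--Lipschitz theorem. For $\beta<1$, use the field $(v(t,x_1,x_2),0,\dots,0)$ on $\T^d$.

Countably many continuous functions separate the points of $\T^2$. Hence one of them, say $\varphi$, is non-constant on $\cF_T(x)$ for a set of $x$ of positive measure. The trajectories of $v$ form a compact subset of $C([0,T];\T^2)$. We can therefore select, measurably in $x$, a trajectory from $x$ that maximizes $\varphi(X_T)$ and another that minimizes it. The push-forwards of the Lebesgue measure under the two selections solve the continuity equation. They give different integrals of $\varphi$ at time $T$.
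\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}

We fix $N$, and from now on $\cT_k$ stands for $\cT_k\cap\cT^N$. In Sections \ref{sec:boot}--\ref{sec:flight} the parameter $\alpha$ is arbitrary, and we control the solution until one of the dipoles is found to be wrongly aimed. We choose $\alpha$ in Section \ref{sec:shoot}, and we study material arcs in Section \ref{sec:arcs}.

In estimates for generation $k$, constants may depend on $T$, $\bar\omega$, $b_k$ and the earlier generations. They never depend on $n_k,n_{k+1},\dots$, on $N$ or $\alpha$, or on the rectangle considered. We take $n_k$ large in terms of these constants. This imposes finitely many conditions on each $n_k$.

\subsection{Decomposition of the velocity and bootstrap assumptions}\label{sec:boot}
Let $v$ be the solution with datum \eqref{def:data}, and let $X$ be its flow. We write $\bar\omega(t)$, $\omega_R(t)$, $\rho_{R,j}(t)$ and $S_{R,j}(t)$ for the objects transported by $X_t$. We call the sets $S_{R,j}(t)$ the \emph{patches} of $R$, and we denote their centroids by $z_{R,j}(t)$.

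Fix a smooth function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $R$ of level $n$ define the near field
\[
u_R=\Big(\chi\big(\tfrac{|x|}{d_n}\big)\frac{x^\perp}{2\pi|x|^2}\Big)*\omega_R .
\]
It is divergence-free and supported within distance $d_n$ of the patches of $R$. We also set
\[
W_k=\sum_{R\in\cT_k}(K*\omega_R-u_R),\qquad \omega^{<k}=\bar\omega+\sum_{k'<k}\sum_{R\in\cT_{k'}}\omega_R,\qquad U_k=K*\omega^{<k}+\sum_{k'\geq k}W_{k'} .
\]
We think of $U_k$ as the ambient velocity seen by generation $k$. We have $U_{k+1}=U_k+\sum_{R\in\cT_k}u_R$, and $U_k=v$ when $n_k>N$.

For fixed $N$ these fields are divergence-free and log-Lipschitz. Let $\Phi^k$ be the flow of $U_k$, and put
\[
Y^k_t=(\Phi^k_t)^{-1}\circ\Phi^{k+1}_t .
\]

The shape of the triangle of centroids of $R$ is described by the continuous functions $r_R,\vartheta_R,\xi_R$ given by
\begin{equation}\label{def:xi}
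-\frac{z_{R,2}-z_{R,3}}{z_{R,1}-z_{R,3}}=e^{r_R+i\vartheta_R},\qquad \vartheta_R(0)=\frac\pi2,\qquad \xi_R=\vartheta_R-\arctan(\sinh r_R).
\end{equation}
While the dipole is far from the third vortex, $\xi_R$ is essentially the angle by which it is aimed off target.

Let $t_*=t_*(\alpha)\leq T$ be the largest time such that the following hold on $[0,t_*]$, for all $k$ and all $R\in\cT_k$. Here $n$ is the level of $R$.
\begin{itemize}
\item[(B1)] $S_{R,1}(t)\cup S_{R,3}(t)\subset B(\Phi^k_t(P_R(t)),d_n)$ and $S_{R,2}(t)\subset B(\Phi^k_t(Q_R),d_n)$.
\item[(B2)] The patches of $R$ are at distance at least $4d_n$ from $X_t(Z_{k-1})$ and from the patches of every other rectangle of $\cT_k$.
\item[(B3)] $S_{R,j}(t)\subset B(z_{R,j},\eps_n^{1/4}a_n)$, and $|z_{R,j}-z_{R,l}|\geq c_ka_n$ for $j\neq l$.
\item[(B4)] $|\xi_R|\leq\pi/4$.
\end{itemize}
The constant $c_k\in(0,\frac12)$ is fixed in Section \ref{sec:flight}. All four conditions hold strictly at $t=0$. We will show that (B1)--(B3) hold strictly on all of $[0,t_*]$. Until Section \ref{sec:shoot} we assume $t\leq t_*$.

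\begin{lemma}\label{lem:far}
For every $x\in\T^2$,
\begin{equation}\label{eq:sum}
\sum_{R\in\cT_k}\sum_{j=1}^3\frac{\Gamma_{n(R)}}{\max\{d_{n(R)},\dist(x,S_{R,j}(t))\}^{2}}\leq\lambda_{n_k}^{-2},\qquad \|W_k(t)\|_{C^1}\leq\lambda_{n_k}^{-1},
\end{equation}
where $n(R)$ is the level of $R$. Moreover $|U_k|+|v|\leq C$ and \eqref{eq:modulus} holds, with $C$ depending only on $\|\bar\omega\|_{L^\infty}$.
\end{lemma}

\begin{proof}
By (B1) and (B2), a ball of radius $\varrho\geq d_n$ meets $O(\varrho^2/d_n^2)$ patches of level $n$ in $\cT_k$. Summing over dyadic $\varrho$, level $n$ contributes $O(\lambda_n^{-3}|\log d_n|)$ to the first sum. This proves the first bound. The second follows, because the kernel that produces $K*\omega_R-u_R$, and its gradient, are $O(\max\{d_n,|x|\}^{-2})$.

The near fields of level $n$ in one generation have disjoint supports. Each of them is $O(\lambda_n^{507}d_n)$ and has log-Lipschitz constant $O(\lambda_n^{507})$. So the sum of all near fields is bounded, and its oscillation at distance $\varrho\leq\frac12$ is
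\[
\les\sum_nn\lambda_n^{507}\min\{L_n,\varrho|\log\varrho|\}\les\varrho\exp(C|\log\varrho|^{2/3}).
\]
To see the last inequality, split the sum at the first $n$ with $L_n\leq\varrho$. Finally, $K*\bar\omega(t)$ is log-Lipschitz with constant $O(\|\bar\omega\|_{L^\infty})$.
\end{proof}

\subsection{Estimates of the ambient flows}

\begin{lemma}\label{lem:amb}
The following hold for every $k$.

\noindent(1). Let $F$ be a compact set disjoint from $E_1\cup\dots\cup E_{k-1}$. There are $c_F,C_F>0$ such that $U_k(t)$ has log-Lipschitz constant at most $C_F$ on $B(\Phi^k_t(x),c_F)$, for all $x\in F$.

\noindent(2). There are $b_k',\Lambda_k>0$ such that $\dist(\Phi^k_t(\Omega_k),X_t(Z_{k-1}))\geq4b'_k$, and $U_k(t)$ is $\Lambda_k$-Lipschitz on the $b_k'$-neighbourhood of $\Phi^k_t(\Omega_k)$.

\noindent(3). For $R\in\cT_k$ we have $\supp u_R(t)\subset\Phi^k_t(\cN_R(t))$. Consequently a curve $t\mapsto Y^k_t(x)$ is at rest whenever it lies outside all zones $\cN_R(t)$, $R\in\cT_k$.
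\end{lemma}

\begin{proof}
For $k=1$, assertion (1) follows from \eqref{eq:sum}. We show that (1) for $k$ implies (2) and (3) for $k$, and then (1) for $k+1$. Only (B1) and (B2) will be used.

By (1) and Osgood's inequality, for every $b>0$ there is $b'>0$ such that
\begin{equation}\label{eq:osgood}
x\in F,\quad |y-x|\geq b\quad\Longrightarrow\quad|\Phi^k_t(y)-\Phi_t^k(x)|\geq b' .
\end{equation}
By (B2), the near fields of all generations $k'\geq k$ vanish on $X_t(Z_{k-1})$. Hence
\begin{equation}\label{eq:agree}
X_t=\Phi^k_t\quad\text{on }Z_{k-1}.
\end{equation}
So \eqref{eq:osgood} with $F=\Omega_k$ gives $b_k'$.

The function $\omega^{<k}(t)$ is locally constant outside $X_t(Z_{k-1})$. There the field $K*\omega^{<k}$ has harmonic components, and it is bounded by Lemma \ref{lem:far}. Its spatial derivatives of each order are therefore bounded within distance $3b_k'$ of $\Phi^k_t(\Omega_k)$. With \eqref{eq:sum} this proves (2). In particular,
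\begin{equation}\label{eq:bilip}
e^{-\Lambda_kT}|x-y|\leq|\Phi^k_t(x)-\Phi^k_t(y)|\leq e^{\Lambda_kT}|x-y|\qquad\text{for }x,y\in\Omega_k .
\end{equation}

Let $x\in\Omega_k$ and $n\geq n_k$. Gronwall's inequality, backwards in time, and \eqref{par:3} give
\begin{equation}\label{eq:pull}
B(\Phi^k_t(x),2d_n)\subset\Phi^k_t\big(B(x,2e^{\Lambda_kT}d_n)\big)\subset\Phi^k_t(B(x,w_n)).
\end{equation}
With (B1) this proves the inclusion in (3). Outside the supports of the $u_R$, a trajectory of $U_{k+1}$ is a trajectory of $U_k$. This gives the rest of (3).

Now let $F$ be compact and disjoint from $E_1\cup\dots\cup E_k$. Choose $\bar n\geq n_k$ with $F\cap E_{k,\bar n}=\emptyset$. Let $F'$ be the union of $F$ and the closed $w_{n(R)}$-neighbourhoods of all tracks $\sigma_R$ of generation $k$ with $n(R)<\bar n$. Then $F'$ is compact and disjoint from $E_1\cup\dots\cup E_{k-1}$. By Lemma \ref{lem:geo}(1), it is also disjoint from $E_{k,\bar n+1}$.

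We claim that $Y^k_t(F)\subset F'$. A curve starting in $F$ is at rest until it meets a zone, and that zone has level less than $\bar n$. If it leaves the zone of $R$, it is again at rest. By Lemma \ref{lem:geo}(2), the next zone that it meets belongs to $R$ or to the parent of $R$. This proves the claim.

The near fields of $\cT_k$ with level above $\bar n$ are supported in $\Phi^k_t(E_{k,\bar n+1})$. By \eqref{eq:osgood} for $F'$, this set stays at a fixed distance from $\Phi^k_t(F')\supset\Phi^{k+1}_t(F)$. The finitely many remaining near fields of $\cT_k$ have fixed log-Lipschitz constants. So (1) for $k$ and $F'$ implies (1) for $k+1$ and $F$.
\end{proof}

We can now improve (B2). By (B1) and Lemma \ref{lem:amb}(2), the patches of $\cT_k$ are at distance at least $3b_k'$ from $X_t(Z_{k-1})$. Consider the patches of two rectangles of $\cT_k$ with levels $n\leq n'$. By Lemma \ref{lem:geo}(2) and \eqref{eq:bilip}, they are at distance at least $e^{-\Lambda_kT}m_{n+1}-2d_n\geq5d_n$. So (B2) holds strictly.

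\subsection{Estimates of the patches}\label{sec:patch}
Fix $R\in\cT_k$ of level $n$. We omit the index $R$, and we omit the index $n$ except on $d_n$. Since $\partial S_j(0)\subset Z_k$, \eqref{eq:agree} shows that $S_j(t)=\Phi^{k+1}_t(S_j(0))$. The same is true of all patches of $\cT_k$.

On the ball $\cB=B(z_j,c_ka/2)$ we write
\[
U_{k+1}=g_j\Gamma\,\nabla^\perp(\log|\cdot|*\rho_j)+G+f,\qquad f=\sum_{k'>k,\ b'_{k'}<d_n}W_{k'} .
\]
For given $k'$, only finitely many levels $n$ satisfy $d_n>b'_{k'}$. We require $\lambda_{n_{k'}}^{-1}\leq2^{-k'}\eps_n^5V_n$ for all of them. Then $|f|\leq\eps^5V$ by \eqref{eq:sum}.

\begin{lemma}\label{lem:G}
On $\cB$ the field $G$ is divergence-free, and its curl is a constant independent of $t$ and $x$. With $D_t=\partial_t+\dot z_j\cdot\nabla$,
\[
|\nabla G|\les\Gamma a^{-2},\qquad|D_t\nabla G|\les(\Gamma a^{-2})^2 .
\]
\end{lemma}

\begin{proof}
The field $G$ is a sum of terms of four kinds. Each of them is divergence-free, with curl independent of $(t,x)$ on $\cB$. Recall that $|v|+|\dot z_j|\les1$.

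\emph{Earlier generations.} On the $b_k'$-neighbourhood of $\cB$, the function $\omega^{<k}(t)$ equals a constant $\omega_*$. This constant does not depend on $t$, because $S_j(t)\subset\cB$. The spatial derivatives of $K*\omega^{<k}$ are $O(1)$ on $\cB$. Moreover $\partial_t\omega^{<k}=-\dv(v(\omega^{<k}-\omega_*))$, and this flux is bounded and vanishes on that neighbourhood. So $D_t\nabla K*\omega^{<k}=O(1)$.

\emph{Later generations with $b'_{k'}\geq d_n$.} Their patches are at distance at least $3b'_{k'}$ from $\partial S_j(t)$, and so at least $2b'_{k'}$ from $\cB$. Hence $W_{k'}=\sum_{R'\in\cT_{k'}}K*\omega_{R'}$ on $\cB$. The vorticity of $\cT_{k'}$ has $L^1$ norm at most $\lambda_{n_{k'}}^{-8}$ and moves with bounded speed. Thus, for $n_{k'}$ large,
\[
|\nabla W_{k'}|+|D_t\nabla W_{k'}|\leq C\lambda_{n_{k'}}^{-8}(b'_{k'})^{-3}\leq2^{-k'} .
\]

\emph{The smooth part of the field of $S_j$.} The term $2\pi g_j\Gamma K_0*\rho_j$ contributes $O(1)$ to both estimates.

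\emph{The other patches of $\cT_k$.} Let such a patch have level $n'$, uniform density $\rho'$, and distance $\varrho$ from $\cB$. Its diameter is much smaller than $\varrho$. Its contribution to $G$ is a bounded multiple of $\Gamma_{n'}K*\rho'$, whose gradient is $O(\Gamma_{n'}\varrho^{-2})$. Furthermore
\[
D_t\nabla K*\rho'(x)=\int\nabla^2K(x-y)\big(\dot z_j-U_{k+1}(y)\big)\rho'(y)\,\dif y .
\]
On this patch, $U_{k+1}$ equals the planar field of the patch itself, plus $U_k$, plus $O(V_{n'})$. Likewise $\dot z_j=U_k(z_j)+O(V_n)$. The planar kernel is odd, so symmetrization gives
\[
\Big|\iint\nabla^2K(x-y)\frac{(y-y')^\perp}{|y-y'|^2}\rho'(y)\rho'(y')\,\dif y\,\dif y'\Big|\les\varrho^{-4}.
\]
Using Lemma \ref{lem:amb}(2), we obtain
\[
\Gamma_{n'}|D_t\nabla K*\rho'|\les\frac{\Gamma_{n'}}{\varrho^2}\Big(\frac{\Gamma_{n'}}{\varrho^2}+\frac{V_n+V_{n'}}{\varrho}+1\Big).
\]
For the two other patches of $R$ we have $\varrho\gtrsim a$, and the right side is $O(\Gamma^2a^{-4})$. For all remaining patches, $\varrho\geq3d_{\min(n,n')}$ by (B2), so the bracket is $O(\lambda^{12})$ by \eqref{par:3}. By \eqref{eq:sum}, their total contributions to $\nabla G$ and $D_t\nabla G$ are $O(1)$ and $O(\lambda^{12})$. Since $\Gamma a^{-2}=\lambda^{27}$, the lemma follows.
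\end{proof}

Take $a$ as the unit of length and $a^2/\Gamma$ as the unit of time. The time interval then has length at most $T\lambda^{27}\leq\eps^{-1/8}$, so Lemma \ref{lem:conf} applies. It gives
\[
S_j(t)\subset B(z_j,\tfrac12\eps^{1/4}a),\qquad \dot z_j=G(t,z_j)+O(\eps^{1/2}V).
\]
The inclusion improves the first part of (B3).

At $z_j$, the planar field of another patch of $R$ differs from that of a point vortex at its centroid by $O(\eps^{1/2}V)$. This follows from Taylor's formula and (B3). Near the patches of $R$ we have $U_{k+1}=U_k+u_R$. The difference between $u_R$ and the planar field of $\omega_R$ is $O(\Gamma/d_n)=O(\lambda^{-8}L)$, and its Lipschitz constant is $O(\lambda^{-3})$. Finally, $\eps^{1/2}V=\lambda^{-93}a$. Altogether,
\begin{equation}\label{eq:pv}
\dot z_j=\sum_{l\neq j}\frac{ig_l\Gamma}{\overline{z_j-z_l}}+h_j,\qquad|h_j-h_l|\leq(\Lambda_k+1)|z_j-z_l|,\qquad|h_j-U_k(t,z_j)|\leq\kappa L .
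\end{equation}

\subsection{Flight and capture}\label{sec:flight}
We apply Lemma \ref{lem:three} to \eqref{eq:pv}, and we define $c_k$ to be the constant $c(\Lambda_k+1,T)$ of that lemma. This is legitimate, since $\Lambda_k$ does not depend on $c_k$. We obtain $|z_j-z_l|\geq2c_ka$, which improves the second part of (B3). With $p=z_1-z_3$ and $q=z_2-z_3$, we also obtain
\begin{equation}\label{eq:pq}
|p|+|q-(Q-P(t))|\les\kappa L .
\end{equation}

It remains to locate the triple. Its centre of vorticity is
\[
\zeta=\frac{\sum_jg_jz_j}{\sum_jg_j}=z_2+p-\frac{\mu}{1+\mu}\,q=z_2+O(\kappa L).
\]
The point vortex terms cancel in $\dot\zeta$. Therefore
\[
\dot\zeta=h_2+(h_1-h_3)-\frac\mu{1+\mu}(h_2-h_3)=U_k(t,\zeta)+O(\kappa L).
\]
Gronwall's inequality gives $\zeta=\Phi^k_t(Q)+O(\kappa L)$.

For $t\leq\tau$, Lemma \ref{lem:amb}(2) gives
\[
\Phi^k_t(Q)-\Phi^k_t(P(t))=Q-P(t)+O(\tau L).
\]
For $t\geq\tau$ this is trivial, since $P(t)=Q$. Combining these estimates with \eqref{eq:pq},
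\[
|z_2-\Phi^k_t(Q)|+|z_1-\Phi^k_t(P(t))|+|z_3-\Phi^k_t(P(t))|\les\kappa L=\lambda^{-1}d_n .
\]
So (B1) holds strictly as well.

\subsection{Choice of the parameters $\alpha$}\label{sec:shoot}
We have shown that $t_*(\alpha)$ is the first time at which $\max_R|\xi_R|=\pi/4$, or $T$ if there is no such time. The centroids depend continuously on $(t,\alpha)$ and are $C^1$ in $t$. By Lemma \ref{lem:three}(3), any $|\xi_R|$ that reaches $\pi/4$ at time $t_*$ has positive derivative there. It follows that $t_*$ is continuous on the box $\prod_{R\in\cT^N}[-\kappa_{n(R)},\kappa_{n(R)}]$. So are the functions
\[
\Xi_R(\alpha)=\xi_R(t_*(\alpha))-\xi_R(0),\qquad R\in\cT^N .
\]
By Lemma \ref{lem:three}(4), $\pm\Xi_R\leq0$ on the face $\alpha_R=\pm\kappa_{n(R)}$.

The Poincar\'e--Miranda theorem states that a continuous map on a box with these sign conditions has a zero. Let $\alpha^N$ be such a zero. For this parameter, $|\xi_R(t_*)|=|\xi_R(0)|<\pi/4$ for every $R$. Hence $t_*=T$.

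From now on $\alpha=\alpha^N$, so all the estimates above hold on $[0,T]$. In particular Lemma \ref{lem:far} proves Proposition \ref{prop:main}(1).

\subsection{Stretching of material arcs}\label{sec:arcs}
Fix $k$ and write $Y=Y^k$. For $R\in\cT_k$ of level $n$, define the \emph{corridor}
\[
\cC_R=\{m_n-2w_n\leq y_1\leq L_n-m_n-2w_n,\quad|y_2-(L_{n+1}-2m_{n+1})|\leq2w_n\}.
\]
It lies within distance $3w_n$ of $\sigma_R$, and it misses $B(Q_R,w_n)$. A \emph{crossing} of $\cC_R$ is an arc in $\cC_R\cap\{4m_n\leq y_1\leq L_n-4m_n\}$ that joins the two long sides.

\begin{lemma}\label{lem:pass}
Let $R\in\cT_k$ have level $n$ and parent $R'$, and let $J$ be a set. If $Y_{\tau_{n+1}}(J)$ contains a crossing of $\cC_R$, then $Y_{\tau_n}(J)$ contains a crossing of $\cC_{R'}$.
\end{lemma}

\begin{proof}
We use the coordinates of $R$. Let $t'\in(\tau_{n+1},\tau_n)$ be the time at which $P_R$ reaches $y_1=L_n-\frac32m_n$.

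By Lemma \ref{lem:geo}(3), during $[\tau_{n+1},\tau_n]$ the zones meet $\cC_R$ only in the disc $B(P_R(t),w_n)$. Up to time $t'$ this disc lies in the interior of $\cC_R$. By Lemma \ref{lem:amb}(3), the map $\Theta=Y_{t'}\circ Y_{\tau_{n+1}}^{-1}$ is therefore a homeomorphism of $\cC_R$ that fixes the boundary pointwise.

Take $x\in S_{R,3}(0)$. By (B1) and \eqref{eq:pull}, $|Y_t(x)-P_R(t)|\leq w_n$ for all $t$. So the point $x'=Y_{\tau_{n+1}}(x)$ has $y_1<3m_n$, while $\Theta(x')$ has $y_1\geq L_n-\frac32m_n-w_n$.

Let $I_-$ be the segment, parallel to the track, from the rear side of $\cC_R$ to $x'$. Let $I_+$ be the parallel segment from $\Theta(x')$ to the front side. The path $I_-\cup\Theta^{-1}(I_+)$ joins the two short sides inside $\cC_R$, so it meets the given crossing $J'$. Since $I_-$ misses $J'$, the arc $\Theta(J')$ meets $I_+$.

The endpoints of $\Theta(J')$ are those of $J'$. Hence $\Theta(J')$ contains a subarc $J''$ which lies in the band
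\[
|y_1-(L_n-2m_n)|\leq 2w_{n-1}=\tfrac15m_n
\]
and joins its two sides. Since $J''\subset R$, it is a crossing of $\cC_{R'}$. During $[t',\tau_n]$ the disc $B(P_R(t),w_n)$ lies beyond the band, so $J''$ stays at rest.
\end{proof}

Now let $t\in(0,T]$. If $t\geq\tau_{n_k}$, put $n=n_k$. Otherwise choose $n\geq n_k$ with $\tau_{n+1}\leq t\leq\tau_n$. Let $N\geq n$, let $R_N\in\cT_k$ have level $N$, and let $R_n$ be the rectangle of level $n$ in $\cT_k$ that contains it.

Let $J$ be the segment $\cC_{R_N}\cap\{y_1=L_N/2\}$. There are no vortices of level $N+1$, so $J$ is at rest under $Y$ until time $\tau_{N+1}$. By Lemma \ref{lem:pass} and induction, $Y_{\tau_{n+1}}(J)$ contains a crossing of $\cC_{R_n}$.

The endpoints of this crossing are at distance $2w_n$ from $\sigma_{R_n}$. By Lemma \ref{lem:geo}(3) they meet no zone during $[\tau_{n+1},t]$. Thus $\diam Y_t(J)\geq4w_n$, and by \eqref{eq:bilip}
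\[
\diam\Phi^{k+1}_t(J)\geq4e^{-\Lambda_kT}w_n=:c(k,t).
\]

Finally, $X_t=\Phi^{k+1}_t\circ Y^{k+1}_t\circ Y^{k+2}_t\circ\cdots$, where only generations $k'$ with $n_{k'}\leq N$ contribute. For such $k'>k$, the map $Y^{k'}_t$ is the identity outside $\Omega_{k'}$. The rectangle $R_N$ meets $E_k\subset Z_{k'-1}$, and its diameter is less than $2L_N<b_{k'}$. So it misses $\Omega_{k'}$. Therefore $X_t(J)=\Phi^{k+1}_t(J)$, and Proposition \ref{prop:main} is proved. \qed

\appendix

\section{Some technical tools}\label{app:tools}

The two lemmas below are variants of results of \cite{YY22,Mey25}, and the proofs follow the ideas of those papers. For a density $\rho$ on $\R^2$ let
\[
\cE(\rho)=\iint\log|x-y|\,\rho(x)\rho(y)\,\dif x\,\dif y .
\]
Let $\rho^*_z$ be the uniform probability density on $B(z,\eps)$. We use the Riesz rearrangement inequality \cite[Theorem 3.7]{LL01} in the following form: if $\psi$ is non-decreasing, then discs minimize $\iint_{S\times S}\psi(|x-y|)$ among bounded sets $S$ of given area.

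\begin{lemma}\label{lem:riesz}
Let $\rho$ be the uniform probability density on a bounded set $S$ of area $\pi\eps^2$. Suppose that $\cD=\cE(\rho)-\cE(\rho^*_0)\leq1$. Then there is a point $z'$ such that
\[
\|\rho-\rho_{z'}^*\|_{L^1}\leq C\sqrt{\cD},\qquad\int_{|x-z'|>C\eps}\rho\leq\cD,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
By scaling we take $\eps=1$. Since $\rho\leq1/\pi$, the negative part of the logarithm contributes a bounded amount to each potential below. In particular $\iint\log_+|x-y|\,\rho(x)\rho(y)\leq C$. So we may choose the origin such that $\int\log_+|x|\,\rho\leq C$.

Let $M$ be a large absolute constant. Then $B(0,M/2)$ carries at least half of the mass. Write $\rho=\rho_{\rm in}+\rho_{\rm out}$, where $\rho_{\rm in}$ is the restriction to $B(0,M)$, and let $\theta$ be the mass of $\rho_{\rm out}$. Let $\rho'$ be $1/\pi$ times the indicator of a subset of $B(0,2)\setminus S$ of area $\pi\theta$. For $\tilde\rho=\rho_{\rm in}+\rho'$ we have
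\begin{align*}
\cE(\rho)-\cE(\tilde\rho)&=\int\rho_{\rm out}\,\log|\cdot|*(2\rho_{\rm in}+\rho_{\rm out})-\int\rho'\,\log|\cdot|*(2\rho_{\rm in}+\rho')\\
&\geq\theta\big(\log(M/2)-C\big)\geq\theta .
\end{align*}
By Riesz's inequality, $\theta\leq\cD$ and $0\leq\cE(\tilde\rho)-\cE(\rho_0^*)\leq\cD$.

The function $\psi(\varrho)=\log\varrho-\min\{\varrho,2M\}^2/(8M^2)$ is non-decreasing. Let $z'$ be the centroid of $\tilde\rho$. Riesz's inequality for $\psi$ gives
\[
4M^2\cD\geq\int|x-z'|^2(\tilde\rho-\rho^*_{z'})=\int\big||x-z'|^2-1\big|\,|\tilde\rho-\rho^*_{z'}|\gtrsim\|\tilde\rho-\rho^*_{z'}\|_{L^1}^2 .
\]
The last step uses that $\{||x|^2-1|\leq \varrho\}$ has area at most $2\pi\varrho$. Since $\|\rho-\tilde\rho\|_{L^1}=2\theta$ and $|z'|\leq M$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:conf}
Given $c_0,C_0>0$, the following holds for all small $\eps$. Let $S(t)$, $0\leq t\leq t_*\leq\eps^{-1/8}$, be the image of a disc of radius $\eps$ under the flow of a divergence-free log-Lipschitz field. Let $\rho$ be its uniform probability density, $z$ its centroid, and $\phi=\log|\cdot|*\rho$.

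Assume that $S(t)\subset B(z,\eps^{1/4})$, and that on $B(z,c_0)$ the field equals $g\nabla^\perp\phi+G+f$. Here $g$ is a constant with $\frac12\leq|g|\leq2$, $\dv G=0$, $\curl G$ is independent of $(t,x)$, and
\[
|f|\leq\eps^5,\qquad|\nabla G|+|(\partial_t+\dot z\cdot\nabla)\nabla G|\leq C_0 .
\]
Then $S(t)\subset B(z,\frac12\eps^{1/4})$ and $|\dot z-G(t,z)|\les\eps^{1/2}$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
We use the coordinate $y=x-z(t)$ and write $\rho^*=\rho^*_0$. Define $H$ by
\[
\nabla^\perp H(t,y)=G(t,z+y)-G(t,z),\qquad H(t,0)=0 .
\]
Then $\Delta H$ is a constant, $\partial_tH$ is harmonic, and $|H|+|\partial_tH|\les|y|^2$. Interior estimates give $|\nabla^3H|\les1$ on $B(0,c_0/2)$.

We have $\int\rho\nabla\phi=0$ and $\int y\rho=0$. Hence, with $e=\int\rho\,\nabla^\perp H$,
\[
\dot z=G(t,z)+e+O(\eps^5),\qquad|e|\les\int|y|^2\rho\leq\eps^{1/2}.
\]
This is the second assertion. The particles of the patch satisfy
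\begin{equation}\label{eq:y}
\dot y=\nabla^\perp(g\phi+H)-e+O(\eps^5).
\end{equation}

\emph{Step 1: the energy.} We claim that $\cD(t)=\cE(\rho(t))-\cE(\rho^*)\leq\eps^3$. It vanishes at $t=0$. As long as the claim holds, Lemma \ref{lem:riesz} gives a point $z'$ with $|z-z'|\les\eps\cdot\eps^{3/2}+\eps^{1/4}\eps^3$. Therefore
\begin{equation}\label{eq:close}
\|\rho-\rho^*\|_{L^1}\les\eps^{3/2},\qquad\int_{|y|>C\eps}\rho\leq\eps^3,\qquad\int|y|^2|\rho-\rho^*|\les\eps^{7/2}.
\end{equation}
We have $|\nabla\phi|\les\eps^{-1}$, and $e$ is orthogonal to $\int\rho\nabla H$. So \eqref{eq:y} gives
\[
\frac{\dif}{\dif t}\Big(\frac g2\cE(\rho)+\int H\rho\Big)=\int\rho\,\partial_tH+O(\eps^4).
\]
By the mean value property, $\int\rho^*\partial_tH=0$, and $\int H\rho^*=\eps^2\Delta H/8$ is independent of $t$. Together with \eqref{eq:close} this yields
\[
\cD(t)\les(1+t)\eps^{7/2}\les\eps^{27/8}.
\]
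The claim follows by continuity.

\emph{Step 2: the support.} Let $\frac14\eps^{1/4}\leq|y|\leq\eps^{1/4}$. The part of $\rho-\rho^*$ in $B(0,C\eps)$ contributes $O(\eps^{5/4})$ to $\nabla\phi(y)$. The rest has mass at most $\eps^3$ and density at most $\eps^{-2}$, so it contributes $O(\eps^{1/2})$. Thus
\[
\nabla\phi(y)=\frac{y}{|y|^2}+O(\eps^{1/2}).
\]
Let $\Psi=g\log|y|+H$. By \eqref{eq:y}, a particle in this annulus satisfies $\dot y=\nabla^\perp\Psi+O(\eps^{1/2})$. Hence
\[
\Big|\frac{\dif}{\dif t}\Psi(t,y(t))\Big|\les|\partial_tH|+\eps^{1/2}|\nabla\Psi|\les\eps^{1/4}.
\]
So $\log|y|$ changes by $O(\eps^{1/8})$ during any stay in the annulus. Particles can enter the annulus only through its inner circle. Therefore none of them reaches $|y|=\frac12\eps^{1/4}$.
\end{proof}

\section{The three-vortex building block}\label{app:three}

We consider one rectangle of level $n$ and omit the indices $R$ and $n$. The strengths $g_j$ are as in \eqref{def:omR}, and $r,\vartheta,\xi$ are as in \eqref{def:xi}. We put $p=z_1-z_3$ and $q=z_2-z_3$.

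\begin{lemma}\label{lem:three}
Given $\Lambda,T>0$, there is $c=c(\Lambda,T)\in(0,\frac12)$ such that the following holds for all large $n$. Let $z_1,z_2,z_3$ be $C^1$ curves on $[0,t_*]\subset[0,T]$, distinct at each time, which start from $A+iae$, $Q$ and $A$. Suppose that
\[
\dot z_j=\sum_{l\neq j}\frac{ig_l\Gamma}{\overline{z_j-z_l}}+h_j,\qquad|h_j-h_l|\leq\Lambda|z_j-z_l|,\qquad|\xi|\leq\frac\pi4 .
\]
Then on $[0,t_*]$, with implicit constants depending only on $\Lambda$ and $T$:

\noindent(1). $|z_j-z_l|\geq2ca$ for $j\neq l$.

\noindent(2). $|p|+|q-(Q-P(t))|\les\kappa L$.

\noindent(3). $\xi\dot\xi>0$ whenever $|\xi|=\pi/4$.

\noindent(4). If $\alpha=\pm\kappa$, then $\pm(\xi(t)-\xi(0))\leq0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the reduced equations.} Subtracting the equations gives
\begin{equation}\label{eq:pqdot}
\dot p=\frac{i\Gamma\,\bar p}{\bar q\,(\bar p-\bar q)}+\frac{i\mu\Gamma}{\bar p}+O(|p|),\qquad\dot q=-(1+\mu)\frac{i\Gamma\,\bar q}{\bar p\,(\bar p-\bar q)}+O(|q|).
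\end{equation}
Let $\nu=\Gamma/(|p||q|)$. Since $\dot r+i\dot\vartheta=\dot q/q-\dot p/p$, we find
\begin{equation}\label{eq:rth}
\dot r+i\dot\vartheta=-\nu\,\frac{\sin\vartheta\,(\cosh r+2\cos\vartheta)+i\sinh r\cos\vartheta}{\cosh r+\cos\vartheta}-\frac{i\mu\Gamma}{|p|^2}+O(\delta),
\end{equation}
where $\delta=1+|\mu|\Gamma/(|p||p-q|)$.

Let $\gamma=\arctan(\sinh r)$. Then $\sin\gamma=\tanh r$ and $\cos\gamma=\dif\gamma/\dif r=1/\cosh r$. For $\xi=\vartheta-\gamma$ we obtain
\begin{equation}\label{eq:xidot}
\dot\xi=\nu\,\frac{\sin\xi+\sin2\vartheta\cos^2\gamma}{1+\cos\vartheta\cos\gamma}-\frac{\mu\Gamma}{|p|^2}+O(\delta).
\end{equation}
Note that $\mu\Gamma/a^2=\alpha/\tau$, which has modulus at most $\lambda$.

\emph{Step 2: the size of the triangle.} Since $|\vartheta|\leq3\pi/4$,
\[
|p-q|^2=|p|^2+|q|^2+2|p||q|\cos\vartheta\asymp\max\{|p|,|q|\}^2 .
\]
The quantity $I=|q|\,(|p|/|p-q|)^{1+\mu}$ is an exponential of the point vortex Hamiltonian, so only the terms $h_j$ change it. Hence $|\frac{\dif}{\dif t}\log I|\leq4\Lambda$, and $I\asymp a$.

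Suppose that $|r|\leq r(0)+1$ up to a given time. Then $|\mu r|\leq1$, so $I\asymp\min\{|p|,|q|\}$. As $e^{r(0)}\leq L/a$, it follows that
\begin{equation}\label{eq:scale}
\min\{|p|,|q|\}\asymp a,\qquad\nu\gtrsim\frac{\Gamma}{aL}=\lambda^7,\qquad\frac{|\mu|\Gamma}{|p|^2}+\delta\les\lambda .
\end{equation}
If $r>0$ and $\cosh r\geq2$, then $\gamma\geq\pi/3$ and $\vartheta\in[\pi/12,3\pi/4]$. In that case
\[
\frac{\sin\vartheta\,(\cosh r+2\cos\vartheta)}{\cosh r+\cos\vartheta}\geq\frac1{10}.
\]
The case $r<0$ is symmetric. So by \eqref{eq:rth} and \eqref{eq:scale},
\begin{equation}\label{eq:decr}
|r|\text{ is strictly decreasing whenever }\cosh r\geq2 .
\end{equation}
Consequently $|r|\leq r(0)$, and \eqref{eq:scale} holds on all of $[0,t_*]$. This proves (1).

If $\xi=\pi/4$, then $\sin2\vartheta\cos^2\gamma=\cos2\gamma\cos^2\gamma\geq-\frac18$. The fraction in \eqref{eq:xidot} is then at least $\frac14$. By symmetry it is at most $-\frac14$ if $\xi=-\pi/4$. With \eqref{eq:scale} this proves (3).

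\emph{Step 3: the flight.} Let $[0,t_1]$ be the largest subinterval of $[0,\min\{t_*,2\tau\}]$ starting at $0$ on which $|q|\geq\kappa L/10$. There $|p|\asymp a$, $\Gamma/|q|^2\les\lambda^{-1}$ and $\delta\les1$. So $\dot p=p\,(i\mu\Gamma|p|^{-2}+O(1))$, and
\begin{equation}\label{eq:p}
p=iae\,\exp(i\alpha t/\tau)\,(1+O(\tau)).
\end{equation}
By \eqref{eq:pqdot}, $\dot q=i\Gamma/\bar p+O(L)=-Ve\exp(i\alpha t/\tau)+O(L)$. Since $\kappa^2\leq\tau$, integration gives
\begin{equation}\label{eq:q}
\frac qe=|Q-A|-Vt-\frac{i\alpha Lt^2}{2\tau^2}+O(\tau L).
\end{equation}

We have $\vartheta-\frac\pi2=\arg(q/(-ip))$ and $\frac\pi2-\gamma\les|p|/|q|\les\lambda^{-14}$. Hence $\xi=\arg(q/e)+O(\kappa)$. The hypothesis $|\xi|\leq\pi/4$ then forces $\operatorname{Re}(q/e)>0$, so $Vt_1\leq|Q-A|+O(\tau L)$. In particular $t_1<2\tau$, and (2) holds on $[0,t_1]$.

If $t_1<t_*$, then $|q(t_1)|=\kappa L/10$. For $t\geq t_1$ we then have $|Q-P(t)|\les\kappa L$. By \eqref{eq:decr} we also have $|r(t)|\leq r(t_1)$, so $\max\{|p|,|q|\}\les ae^{r(t_1)}\les\kappa L$. This completes the proof of (2).

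\emph{Step 4: the extreme parameters.} Let $\alpha=\pm\kappa$. By \eqref{eq:q}, on $[0,t_1]$ we have $|q|\geq L/4$ for $t\leq\tau/2$, and $|q|\geq\kappa L/9$ for $t\geq\tau/2$. Hence $t_1=t_*$.

On this interval $\nu\les\lambda^{13}$ and $\cos\gamma\les\lambda^{-14}$. Moreover $|\xi(0)|\les\lambda^{-20}$. At any time at which $\xi=\xi(0)$, equations \eqref{eq:xidot} and \eqref{eq:p} therefore give
\[
\dot\xi=-\frac\alpha\tau+O(1)=\mp\lambda+O(1).
\]
This proves (4).
\end{proof}

\end{document}
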